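\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\title{A linear bound for the Betti numbers of canonical 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\coef}{\operatorname{coef}}
\newcommand{\divi}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[thm]{}
\newtheorem{question}[thm]{Question}
\newtheorem{exmp}[thm]{Example}

\begin{document}
\begin{abstract}
We study the topology of the canonical model $X$ of a 3-fold of general type.
We prove that the sum of the Betti numbers of $X$ is at most an absolute constant
times $K_X^3$, with no restriction on the canonical index. The same holds for
intersection cohomology. Examples show that the linear order is optimal and that
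no linear bound holds for minimal models.
\end{abstract}
\maketitle

\section{\bf Introduction}
All varieties are defined over $\C$. A smooth projective 3-fold of general type
has a unique canonical model $X$, which has canonical singularities and ample
canonical divisor. We call such an $X$ a {\it canonical 3-fold}. Its basic
numerical invariant is the volume $K_X^3$. For any variety $T$ we write
$b_i(T)=\dim H^i(T,\Q)$ and $b(T)=\sum_i b_i(T)$.

One reason for studying the pluricanonical maps $\varphi_m$, stressed in
\cite{Ch03}, is their use in 3-fold geography \cite{Hunt}. For surfaces,
Noether's inequality $c_2\le 5c_1^2+36$ leads to a bound for all Betti numbers
which is linear in the volume. Since $\varphi_m$ is now known to be birational on
every canonical 3-fold for $m\ge 57$ (\cite{CC,Ch18}), it is natural to ask the
following

\begin{question}\label{Q}
Is $b(X)/K_X^3$ bounded as $X$ runs over all canonical 3-folds?
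\end{question}

For {\it smooth} $X$ with ample canonical divisor, the Euler number was bounded
linearly by Chang and Lopez \cite{CL}; see \cite{DS} for Chern numbers in any
dimension. In the smooth case a fixed multiple of $K_X$ is very ample. A canonical
3-fold, however, may have arbitrarily large index. The boundedness theorem of
Hacon--McKernan, Takayama and Tsuji \cite{HM,Tak,Tsu} bounds $b(X)$ by some
function of $K_X^3$, but does not give the growth of this function. Linear bounds
for the numbers of holomorphic forms are due to Chen and Jiang \cite{CJ}. We know
of no earlier linear bound for $b_2$, $b_3$ or $b_4$ when the index is
unrestricted. Our main result is the following

\begin{thm}\label{Main}
There is an absolute constant $C_0$ such that every canonical 3-fold $X$ satisfies

(1) $b(X)\le C_0K_X^3$;

(2) $\sum_i\dim IH^i(X,\Q)\le C_0K_X^3$.
\end{thm}

The first two examples below show that neither the order of growth nor the
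ampleness assumption can be improved. The third shows the difficulty caused by a
large index.

\begin{exmp}
Let $X$ be the product of three curves of genera $2,2,g$, with $g\ge2$. Then
$K_X^3=48(g-1)$ and $b(X)=72(g+1)$.
\end{exmp}

\begin{exmp}\label{Emin}
For $k\ge3$ let $X_k\subset\mathbb P^3\times\mathbb P^1$ be given by
$xyz\,A=s^kB$. Here $x,y,z$ are three of the coordinates of $\mathbb P^3$, $s$ is a
coordinate of $\mathbb P^1$, and $A,B$ are general forms of bidegrees $(2,k)$,
$(5,0)$. The singularities of $X_k$ are Gorenstein and analytically toric, hence
canonical. The divisor $K_{X_k}=\OO(1,k-2)$ is ample, and $K_{X_k}^3=16k-30$. The
point $x=y=z=s=0$ is the toric singularity attached to a lattice triangle of side
$k$, so $\binom{k-1}2$ crepant divisors lie over it. Thus $b_2$ of a minimal
model of $X_k$ grows at least quadratically in the volume.
\end{exmp}

\begin{exmp}\label{Ebase}
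Let $\C^*$ act on $(\C^2\setminus0)\times\C^2$ with weights $(a,a+1,-2a-1,-1)$.
The quotient is the flipped side of a toric terminal flip. Its canonical sheaf is
$\OO(1)$, so every $m$-canonical form with $0<m<a$ vanishes on the flipped curve
$\mathbb P(a,a+1)$. Compactify the base of the flip without adding singular points,
and take a double cover branched along a general sufficiently ample divisor. Its
pull-back to the flipped side is a canonical 3-fold on which $|mK|$ has a base
curve for all $0<m<a$.
\end{exmp}

The proof of Theorem \ref{Main} has two parts. In Section 2 we bound the Betti
numbers of the complement of the Jacobian divisor of a pluricanonical map, using
Bernstein's multiplicity for modules over the Weyl algebra. In Section 3 we find
two such divisors of bounded degree with no common component. That step is related
to a question of Xu on fixed parts, studied for surfaces by Liu and Xie
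\cite{LXie}. It rests on the gap theorem of Jiang and Liu--Xiao and on a volume
estimate for surfaces which need not be log canonical.

\section{\bf The general method}

\begin{setup}\label{Weyl}{\bf Review of the Weyl algebra.}
Let $A_n=\C\langle t_1,\dots,t_n,\partial_1,\dots,\partial_n\rangle$. By a
filtration of an $A_n$-module $M$ we mean an exhaustive increasing sequence of
finite dimensional subspaces $\Gamma_k$ with
$t_i\Gamma_k+\partial_i\Gamma_k\subset\Gamma_{k+1}$. We use the following facts
(\cite{Ber}, \cite[Chapter 1]{Bj}).

(2.1.1) If $M$ is holonomic and $\Gamma$ is a good filtration, then $\dim\Gamma_k$
is eventually a polynomial with leading term $e(M)k^n/n!$. The multiplicity $e(M)$
is additive in short exact sequences.

(2.1.2) If $M$ has a filtration with $\dim\Gamma_k\le ek^n/n!+o(k^n)$, then $M$ is
holonomic and $e(M)\le e$.

(2.1.3) If $\partial_n$ is locally nilpotent on $M$, then
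$M\cong(\ker\partial_n)\otimes_\C\C[t_n]$.
\end{setup}

The de Rham complex $DR(M)$ is the Koszul complex of
$\partial_1,\dots,\partial_n$ on $M$. The next lemma is Bernstein's finiteness
argument, with the multiplicities recorded.

\begin{lem}\label{DR}
If $M$ is holonomic, then $\sum_i\dim H^i(DR(M))\le e(M)$.
\end{lem}
\begin{proof}
For $n=0$ we have $e(M)=\dim M$. For $n>0$, let $M_0$ be the submodule of elements
killed by a power of $\partial_n$, and put $\overline M=M/M_0$. By (2.1.3),
$\ker\partial_n$ is a holonomic $A_{n-1}$-module of multiplicity $e(M_0)$, and
$\partial_nM_0=M_0$. Hence $M/\partial_nM=\overline M/\partial_n\overline M$.

Take a good filtration $\Gamma$ of $\overline M$. As $\partial_n$ is injective on
$\overline M$, the image of $\Gamma_k$ in the cokernel has dimension at most
$\dim\Gamma_k-\dim\Gamma_{k-1}$. By (2.1.2) the cokernel is holonomic of
multiplicity at most $e(\overline M)$. So
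$e(\ker\partial_n)+e(\operatorname{coker}\partial_n)\le e(M)$. We conclude by
induction, using the long exact sequence relating the de Rham cohomology of $M$,
$\ker\partial_n$ and $\operatorname{coker}\partial_n$.
\end{proof}

\begin{setup}\label{Surf}{\bf Review of surfaces.}
For a nef $\Q$-Cartier divisor $N$ on a projective variety and a smooth point $x$,
the Seshadri constant $\varepsilon(N,x)$ is the infimum of
$N\cdot\Gamma/\mult_x\Gamma$ over irreducible curves $\Gamma\ni x$.

(2.3.1) If $x$ is a very general point of a smooth projective surface, then every
irreducible curve $\Gamma$ with $\mult_x\Gamma=k\ge1$ has $\Gamma^2\ge k(k-1)$
(\cite{EL}).

(2.3.2) Let $Z$ be the fundamental cycle on the minimal resolution of a normal
surface singularity $P$. It contains every exceptional curve $E$, it satisfies
$Z\cdot E\le0$, and $-Z^2$ is at most the multiplicity of $P$ (\cite{Wag}).
\end{setup}

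\begin{setup}\label{Three}{\bf Review of 3-folds.}
We use the log minimal model program as in \cite{KM}, and the following results.

(2.4.1) On a canonical 3-fold, $|57K_X|$ gives a birational map (\cite{Ch18}). In
particular $K_X^3\ge57^{-3}$.

(2.4.2) {\it Gap theorem} (\cite{Jiang}, \cite[Theorem 1.4]{LXiao}). A normal
$\Q$-Gorenstein 3-fold whose discrepancies are all greater than $-\frac1{13}$ has
canonical singularities.

(2.4.3) A terminal 3-fold point of index $r>4$ is analytically
$$(xy=f(z^r,u))\subset\C^4/\tfrac1r(a,-a,1,0),\qquad \gcd(a,r)=1.$$
It is a cyclic quotient point when $f$ has a term linear in $u$
(\cite{Mori,Reid}). At any terminal point of index $r$, a $\Q$-Cartier Weil divisor
becomes Cartier on the index one cover, so its $r$-th multiple is Cartier
(\cite[\S5]{Kaw}).

(2.4.4) Outside a finite set, a 3-fold with canonical singularities has only
quotient singularities (\cite{Reid}).
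\end{setup}

\begin{setup}\label{Van}{\bf Vanishing.}
We use the Kawamata--Viehweg theorem, which on surfaces needs no normal crossing
assumption \cite{Sakai}. Applying it after blowing up points gives two standard
consequences.

(2.5.1) Let $N$ be a nef and big $\Q$-divisor on a smooth projective surface, with
$\varepsilon(N,x)>4$ at very general points. Then $|K+\lceil N\rceil|$ gives a
birational map.

(2.5.2) Let $x$ be a smooth point of a canonical 3-fold with
$(m-1)\varepsilon(K_X,x)>4$. Then $H^0(X,mK_X)$ surjects onto the 1-jets at $x$.
\end{setup}

\begin{setup}\label{Jac}{\bf Set up for Jacobian divisors.}
Let $X$ be a normal projective variety of dimension $n$, with $K_X$ ample and
$\Q$-Cartier. Let $s_0,\dots,s_n\in H^0(X,mK_X)$ be such that the functions
$t_i=s_i/s_0$, $1\le i\le n$, are algebraically independent. Put
$$J=s_0^{n+1}\,dt_1\wedge\dots\wedge dt_n.$$
On the smooth locus, $J$ is the determinant of the matrix formed by the $s_i$ and
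their first derivatives. So $J$ is a nonzero section of $((n+1)m+1)K_X$. We call
$$\divi(s_0J)\sim((n+2)m+1)K_X$$
a {\it Jacobian divisor of level $m$}.
\end{setup}

\begin{thm}\label{Key}
Keep the notation of \ref{Jac}. Let $D\sim dK_X$ be a divisor with
$D\ge\divi(s_0J)$. Then $U=X\setminus D$ is smooth and affine, and
$$b(U)\le(2d)^nK_X^n.$$
\end{thm}
\begin{proof}
Since $D$ is ample, $U$ is affine, and $\OO(U)$ is the union of the spaces
$\Gamma_k=H^0(X,\OO_X(2kD))$. Clearly $t_i\Gamma_k\subset\Gamma_{k+1}$.

Let $\partial_i$ be the derivations of $\C(X)$ with $\partial_it_j=\delta_{ij}$.
They commute, and
$$\partial_ig=\pm\frac{s_0^{n+1}}J\;dg\wedge\bigwedge_{j\ne i}dt_j.$$
The form $s_0^n\bigwedge_{j\ne i}dt_j$ is regular on the smooth locus. So, at the
generic point of any prime divisor, $J\partial_i$ is a regular vector field. Such a
field creates no new pole and raises the order of a pole by at most one. Hence
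$\partial_i\Gamma_k\subset\Gamma_{k+1}$, and $\OO(U)$ is a filtered $A_n$-module.
Since $\dim\Gamma_k=(2dk)^nK_X^n/n!+o(k^n)$, it is holonomic of multiplicity at
most $(2d)^nK_X^n$ by (2.1.2).

Derivations of $\OO(U)$ preserve the prime ideal of each component of the singular
locus \cite{Sei}. On such a component the relations $\partial_it_j=\delta_{ij}$
would make $t_1,\dots,t_n$ algebraically independent, which is impossible. So $U$
is smooth, and $dt_1,\dots,dt_n$ is a basis of $\Omega^1_U$. Thus $DR(\OO(U))$ is
the algebraic de Rham complex of $U$. It computes $H^*(U,\C)$ by \cite{Gro}, and
Lemma \ref{DR} applies.
\end{proof}

\section{\bf Proof of the main theorem}
We must control the components of a Jacobian divisor. These surfaces may be badly
singular, so we begin with surfaces on which only the multiplicities are bounded.

\begin{setup}\label{S}{\bf Set up for surfaces.}
Fix an integer $e\ge2$. Let $S$ be a normal projective surface and $N$ a nef and
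big $\Q$-Cartier integral Weil divisor on $S$. Let $\Sigma$ be the finite set where
$N$ is not Cartier. {\it Assume that $\mult_PS\le e$ for all $P\in\Sigma$.}

Let $\mu:S'\to S$ be the minimal resolution, $Z_P$ the fundamental cycle over
$P\in\Sigma$, and $\mathcal E$ the set of irreducible curves lying over $\Sigma$. We
also write $N$ for $\mu^*N$. Its coefficients along curves outside $\mathcal E$ are
integers.

For a divisor $A$ on $S'$, let $\Delta$ be the exceptional $\Q$-divisor for which
$A+\Delta$ is orthogonal to all $\mu$-exceptional curves. Then
$(A+\Delta)^2=A^2-\Delta^2$ and $\Delta\cdot Z_P=-A\cdot Z_P$. The Hodge index
theorem, the Cauchy--Schwarz inequality and (2.3.2) give
\begin{equation}\label{hodge}
(N\cdot A)^2\ \ge\ N^2\Big(A^2+\frac1e\sum_{P\in\Sigma}(A\cdot Z_P)^2\Big).
\end{equation}
\end{setup}

\begin{lem}\label{Sesh}
In \ref{S}, a very general $x\in S$ satisfies
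$\varepsilon(N,x)\ge\min\{1,\sqrt{N^2/e}\}$.
\end{lem}
\begin{proof}
Let $\Gamma\subset S'$ be an irreducible curve with $\mult_x\Gamma=k\ge1$. Use
(2.3.1) and \eqref{hodge}. If $k\ge2$, then $\Gamma^2\ge k^2/e$, so
$N\cdot\Gamma\ge k\sqrt{N^2/e}$. If $k=1$ and $\Gamma$ meets some $Z_P$, we get the
same bound because $\Gamma^2\ge0$. Otherwise $N$ is Cartier near $\Gamma$, and
$N\cdot\Gamma$ is a positive integer.
\end{proof}

For $\epsilon$-log canonical varieties, volume bounds of the following kind are due
to Birkar \cite{Bir}. We follow him in passing to a bounded birational model, but
we have no lower bound for discrepancies here.

\begin{prop}\label{Vol}
There is a number $c(e)>0$ such that, in \ref{S}, the inequality
$K_S\cdot N\le2N^2$ implies $N^2\ge c(e)$.
\end{prop}
\begin{proof}
Put $\delta=\sqrt{N^2}$. We assume that $\delta$ is small in terms of $e$ and derive
a contradiction. The letter $C$ denotes various constants depending only on $e$.

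{\it Step 1. Every connected reduced curve $\Pi$ over a point $P\in\Sigma$ satisfies}
\begin{equation}\label{self}
\Pi^2\ge-3e-4.
\end{equation}
Write $Z=Z_P$ and $L=K_{S'}+\lceil N\rceil$. We have
$N\cdot(L+Z)\le3\delta^2<\delta/\sqrt e$. By Lemma \ref{Sesh}, no member of $|L+Z|$
passes through a very general point, so $h^0(L+Z)\le1$. Since $H^1(S',L)=0$,
$$1\ge h^0(Z,(L+Z)|_Z)\ge\chi(Z,(L+Z)|_Z)
=\tfrac12(K_{S'}+Z)\cdot Z+\lceil N\rceil\cdot Z.$$
The part of $\lceil N\rceil-N$ over $P$ lies between $0$ and $Z$, so
$\lceil N\rceil\cdot Z\ge Z^2\ge-e$. Hence $K_{S'}\cdot Z\le3e+2$. As $K_{S'}$ is
$\mu$-nef and $p_a(\Pi)\ge0$, adjunction gives \eqref{self}.

{\it Step 2. A model with bounded invariants.}
Let $m=\lceil5\sqrt e/\delta\rceil$. By Lemma \ref{Sesh} and (2.5.1),
$|K_{S'}+\lceil mN\rceil|$ gives a birational map. A general member $H$ of its
movable part is irreducible, nef and big, and $N\cdot H\le(m+2)\delta^2\le C\delta$.
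By \eqref{hodge},
\begin{equation}\label{Hbound}
H^2\le C,\qquad\sum_{P\in\Sigma}H\cdot Z_P\le C.
\end{equation}
The squares of the multiplicities of $H$ at the base points, including infinitely
near ones, sum to at most $H^2$. After these points are blown up, $H$ is smooth and
maps birationally onto a curve of degree at most $H^2$. So $p_a(H)\le C$.

Contract $(-1)$-curves disjoint from $H$ until none is left. We get $p:S'\to W$ with
$W$ smooth, and we regard $H$ as a curve on $W$. By the cone theorem, $K_W+3H$ is nef.
With the bound on $p_a(H)$, this gives $|K_W\cdot H|\le C$ and $K_W^2\ge-C$. We have
$q(W)\le p_a(H)$ because $H^1(W,-H)=0$. Restricting the divisors $K_W-iH$,
$0\le i\le K_W\cdot H$, to $H$ shows that $p_g(W)\le C$. Noether's formula now gives
$b_2(W)\le C$.

On numerical classes of $W$ use the Euclidean norm
$$\|A\|^2=2(A\cdot H)^2/H^2-A^2.$$
It satisfies $|A\cdot A'|\le\|A\|\,\|A'\|$. A nonzero integral class has
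$\|A\|^2\ge1/H^2$. We have $\|K_W\|\le C$, and $\|p_*N\|\le C\delta$ since $p_*N$
is nef.

Let $E_1,\dots,E_s$ be the members of $\mathcal E$ not contracted by $p$. By
\eqref{Hbound}, $\sum H\cdot E_i\le C$. Those with $H\cdot E_i=0$ have linearly
independent classes on $W$. Together with \eqref{self}, this shows
$$s\le C,\qquad\|p_*E_i\|\le C.$$

{\it Step 3. Rounding.}
Let $\eta$ be the reciprocal of a large integer, to be chosen in terms of $e$. The
constants $C$ will not depend on $\eta$. By Dirichlet's theorem there is an integer
$1\le k\le\eta^{-s}$ with
$$k\,p_*N=D_0+\sum\theta_i\,p_*E_i,\qquad D_0\text{ integral},\quad|\theta_i|\le\eta.$$
We may assume $k\delta\le\eta$. Then $\|D_0\|\le C\eta$, so $D_0\equiv0$ if $\eta$ is
small. Put $T=kN-p^*D_0$. Thus $T\equiv kN$, $p_*T=\sum\theta_i\,p_*E_i$, and $T$ has
integer coefficients along curves outside $\mathcal E$.

Factor $p$ as $S'=W_l\to\dots\to W_0=W$, where $W_j$ is the blow-up of a point
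$o_j\in W_{j-1}$, with exceptional curve $F_j$. A curve and its strict transforms get
the same name, and $F_j^*$ is the total transform on $S'$. For a $\Q$-divisor $A$ on
$S'$, with push-forward $A_j$ on $W_j$,
\begin{equation}\label{blow}
\coef_{F_j}A=\mult_{o_j}A_{j-1}-A\cdot F_j^*,\qquad
A_0^2-A^2=\sum_j(A\cdot F_j^*)^2.
\end{equation}
The numbers $d_j=T\cdot F_j^*$ are nonnegative, and
\begin{equation}\label{sumd}
\sum_jd_j=k\,(K_{S'}\cdot N-K_W\cdot p_*N)\le Ck\delta\le C\eta.
\end{equation}

{\it Step 4. All the $\theta_i$ vanish.}
Fix $P\in\Sigma$ such that the reduced fiber $\Pi=\mu^{-1}(P)$ contains some $E_i$.
Since $\Pi$ is connected, its image in each $W_j$ is the curve $\Pi_j$. Call an index
$j$ {\it near} if $o_j\in\Pi_{j-1}$. Taking images, we see:

(a) if $F_j$ meets $\Pi$ on $S'$, then $j$ is near;

(b) if $j$ is near and $o_j\in F_i$ with $i<j$, then $i$ is near.

By \eqref{self} and \eqref{blow}, $\sum_j(\Pi\cdot F_j^*)^2\le C$. Hence
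$\mult_{o_j}\Pi_{j-1}\le C$ for all $j$, and $\Pi\cdot F_j^*\ne0$ for at most $C$
indices. If $j$ is near and $\Pi\cdot F_j^*=0$, then \eqref{blow} shows that
$F_j\subset\Pi$ and that $o_j$ is a smooth point of $\Pi_{j-1}$.

Let $\mathcal B$ consist of $E_1,\dots,E_s$ and of those $F_j\in\mathcal E$ with $j$
near and $F_j\not\subset\Pi$. It has at most $C$ members. Apply \eqref{self} and
\eqref{blow} to $B\in\mathcal B$. We find that $B$ passes through at most $C$ of the
centers $o_j$, with multiplicity at most $C$ at each. Call a near index $j$
{\it special} if $\Pi\cdot F_j^*\neq0$, or if $o_j$ lies on a curve of $W_{j-1}$
belonging to $\mathcal B$. There are at most $C$ special indices.

Let $a_j$ be the maximum of $\eta$ and of the numbers $|\coef_{F_i}T|$ for near
$i\le j$. Suppose that $j$ is near and $a_{j-1}<1$. By (b), every component of
$T_{j-1}$ through $o_j$ has coefficient of absolute value at most $a_{j-1}$. This
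coefficient is not an integer, so the component lies in $\mathcal E$. It is therefore
contained in $\Pi$ or belongs to $\mathcal B$. If $j$ is not special, there is at most
one such component, and it is smooth at $o_j$. So \eqref{blow} gives
$$a_j\le\begin{cases}a_{j-1}+d_j&\text{if $j$ is not special,}\\
Ca_{j-1}+d_j&\text{if $j$ is special.}\end{cases}$$
The second case occurs at most $C$ times. By \eqref{sumd} and induction,
$a_l\le C\eta<1$ once $\eta$ is small enough.

Now take a curve on $S'$ which meets $\Pi$ and is not contained in it. It is not in
$\mathcal E$, so its coefficient in $T$ is an integer. This integer is zero: use (a)
if the curve is $p$-exceptional, and the formula for $p_*T$ if it is not. Hence the
part of $T$ supported on $\Pi$ is orthogonal to every component of $\Pi$. By negative
definiteness it is zero.

This applies to every such $P$, so $p_*T=0$. Then $kN\cdot H=T\cdot H=0$, which is
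impossible since $N$ and $H$ are nef and big.
\end{proof}

The multiplicity bound required in \ref{S} comes from the next lemma.

\begin{lem}\label{Mult}
Let $X'$ be a terminal 3-fold and $G$ a prime $\Q$-Cartier divisor such that
$(X',\frac1{14}G)$ is canonical. Let $P\in G$ be a point where $X'$ has index $r>56$.
Then the normalization of $G$ has multiplicity at most $28$ at each point over $P$.
\end{lem}
\begin{proof}
Use the coordinates of (2.4.3). The preimage $G^\sharp$ of $G$ on the index one cover
is cut out by a semi-invariant function $g$. We first arrange that $g$ contains a
monomial $z^j$ with $j\le14$.

Case 1. $f$ has no term linear in $u$. Give $z$ and $u$ the weights $2/r$ and $1$.
Then $f(z^r,u)$ has integral weight $k\ge2$. Choose $\alpha\in[\frac12,\frac32)$ with
$\alpha\equiv2a/r$ modulo $\mathbb Z$, and give $x,y$ the weights $\alpha$, $k-\alpha$.
This is a primitive vector of $\mathbb Z^4+\mathbb Z\frac1r(a,-a,1,0)$. The initial
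form of $xy-f$ is reduced and irreducible. So the weighted blow-up gives a divisor over
$P$ of discrepancy $(k+\frac2r+1)-k-1=\frac2r$. The order of $G$ along it is at least
the weight of $g$, which is therefore at most $28/r<\frac12$. As $x,y,u$ have weight at
least $\frac12$, the function $g$ contains $z^j$ with $j\le14$.

Case 2. $P$ is the point $\C^3/\frac1r(a,r-a,1)$, with coordinates $x,y,z$ and
$0<a\le r-a$. The blow-up with these weights has discrepancy $1/r$. So $g$ has order
$j\le14$ for the weights $(a,r-a,1)$, and its initial form does not involve $y$. After
the equivariant substitution $x\mapsto x+\lambda z^a$ with $\lambda$ general, $g$
contains $z^j$. We then put $u=xy$ and $f=u$.

In both cases let $j$ be the least exponent with $z^j$ in $g$. Consider the ideal
$\mathfrak q=(u,\,x^r+y^r)$, generated by invariant functions. Its colength on
$G^\sharp$ is the sum, over $\zeta^r=-1$, of the intersection numbers of the plane
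curves
$$\zeta x^2=f(z^r,0)\qquad\text{and}\qquad g(x,\zeta x,z,0)=0.$$
On each branch of the first curve,
$\operatorname{ord}x\ge\frac r2\operatorname{ord}z>j\operatorname{ord}z$. Thus each
intersection number is $2j$. Since $G^\sharp$ is Cohen--Macaulay, $\mathfrak q$ has
Samuel multiplicity $2jr$ on it. The map $G^\sharp\to G$ has degree $r$, so
$\mathfrak q$ has multiplicity $2j\le28$ on $G$. This is the sum of the multiplicities
of $\mathfrak q$ at the points of the normalization over $P$, and each summand is at
least the multiplicity of the point.
\end{proof}

\begin{prop}\label{Div}
There is an absolute constant $c>0$ with the following property. Let $X$ be a canonical
3-fold, $D\in|286K_X|$, and $G$ a component of $D$. Then $\varepsilon(K_X,x)\ge c$ for
very general $x\in G$.
\end{prop}
\begin{proof}
Put $t=\frac1{14}$. Take a resolution $Y\to X$ on which the strict transform $G_Y$ is
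smooth. The pair $(Y,tG_Y)$ is terminal and $K_Y+tG_Y$ is big. Run its minimal model
program to get a $\Q$-factorial log minimal model $X'$, and let $X'\to X''$ be the
morphism to the log canonical model.

Suppose that $G_Y$ is contracted on $X''$. Then $K_{X''}$ is an ample $\Q$-Cartier
divisor. All discrepancies of $X''$ are at least those of $(Y,tG_Y)$, hence at least
$-\frac1{14}$. By (2.4.2), $X''$ is the canonical model $X$ of $Y$. This is absurd,
since $G$ is a divisor on $X$.

So $G_Y$ survives on $X''$. Let $G'$ be its image on $X'$. The pair $(X',tG')$ is again
terminal, and hence so is $X'$. Put
$$\ell=14\cdot56!,\qquad A=\ell\,(K_{X'}+tG').$$
This is a nef integral Weil divisor with $A^2\cdot G'>0$. By (2.4.1),
$A^3\ge\ell^3K_X^3\ge1$. By (2.4.3), $A$ is Cartier except at points of index greater
than $56$.

Let $S$ be the normalization of $G'$ and $N=A|_S$. Since $X'$ has isolated
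singularities, $N$ is an integral Weil divisor class. By Lemma \ref{Mult}, we are in
the situation of \ref{S} with $e=28$. Adjunction and the Hodge index inequality
$(G'^2\cdot A)A^3\le(G'\cdot A^2)^2$ give
$$K_S\cdot N\le(K_{X'}+G')\cdot G'\cdot A
=\tfrac1\ell N^2+(1-t)\,G'^2\cdot A\le N^2+(N^2)^2.$$
So either $N^2\ge1$ or Proposition \ref{Vol} applies. By Lemma \ref{Sesh}, there is an
absolute constant $c_1>0$ with $\varepsilon(N,x)\ge c_1$ for very general $x\in S$.

We now return to $X$. Take a common resolution $\pi:\widetilde Y\to X$,
$\pi':\widetilde Y\to X'$, and let $\widetilde G$ be the strict transform of $G$. Put
$\tau=(\coef_GD)/286\ge1/286$. Since $X$ and $(X',tG')$ are canonical,
$$K_{\widetilde Y}\sim_\Q\tau\widetilde G+R_1,\qquad
K_{\widetilde Y}+t\widetilde G\sim_\Q\tfrac1\ell\pi'^*A+R_2,$$
where $R_1,R_2$ are effective and do not contain $\widetilde G$. Eliminating
$\widetilde G$ gives
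$$\pi^*K_X\sim_\Q\beta\,\pi'^*A+R,\qquad\beta=\frac\tau{\ell(t+\tau)},\qquad
R=\frac{tR_1+\tau R_2}{t+\tau}-K_{\widetilde Y/X}.$$
The divisor $-R$ is $\pi$-nef and $\pi_*R\ge0$. By the negativity lemma, $R\ge0$. Also
$\widetilde G\not\subset\operatorname{Supp}R$ and $\beta\ge1/(22\ell)$.

Let $x\in G$ be very general and $\Gamma\ni x$ an irreducible curve. If
$\Gamma\subset G$, its strict transform is not contained in $\operatorname{Supp}R$, so
$K_X\cdot\Gamma\ge\beta c_1\mult_x\Gamma$. If $\Gamma\not\subset G$, then
$\Gamma\not\subset D$, so $286K_X\cdot\Gamma\ge\mult_x\Gamma$.
\end{proof}

\begin{thm}\label{Open}
There is an absolute constant $C_1$ such that every canonical 3-fold $X$ has a smooth
Zariski open subset $U$ with $\dim(X\setminus U)\le1$ and $b(U)\le C_1K_X^3$.
\end{thm}
\begin{proof}
By (2.4.1) there is a Jacobian divisor $D_1\sim286K_X$ of level $57$. Choose a very
general point $x_i$ on each of its components. Fix an integer $m>1+4/c$, with $c$ as in
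Proposition \ref{Div}. By (2.5.2), $H^0(X,mK_X)$ surjects onto the 1-jets at each
$x_i$. Four general sections therefore define a Jacobian divisor $D_2\sim(5m+1)K_X$
which contains no $x_i$. Hence $\dim(D_1\cap D_2)\le1$.

Put $U_i=X\setminus D_i$ and $U=U_1\cup U_2$. Theorem \ref{Key} applies to $D_1$, $D_2$
and $D_1+D_2$. So $U$ is smooth, and the Mayer--Vietoris sequence gives
$$b(U)\le b(U_1)+b(U_2)+b(U_1\cap U_2)\le24\,(5m+287)^3K_X^3.\qedhere$$
\end{proof}

\begin{lem}\label{Top}
Let $X$ be a projective 3-fold with canonical singularities, and $U$ a smooth open
subset with $\dim(X\setminus U)\le1$. Then both $b(X)$ and $\sum_i\dim IH^i(X,\Q)$ are
at most $2b(U)$.
\end{lem}
\begin{proof}
We use rational coefficients. For $i\ge3$ the map $H^i_c(U)\to H^i(X)$ is onto. By
Poincar\'e duality on $U$,
\begin{equation}\label{high}
\sum_{i\ge3}b_i(X)\le b(U).
\end{equation}
By (2.4.4), $X$ is a rational homology manifold outside a finite set. So the cone
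$\mathcal Q$ of the natural map $\Q_X\to IC_X[-3]$ has finite support. As $X$ is normal,
its cohomology sheaves lie in degrees $1$ and $2$. Thus $H^i(X)\to IH^i(X)$ is onto for
$i\ge3$.

Let $\pi:Y\to X$ be a resolution. Canonical singularities are rational, so the
exponential sequence gives $R^1\pi_*\Q=0$. Hence $H^i(X)\to H^i(Y)$ is injective for
$i\le2$. This map factors through $IH^i(X)$ by the decomposition theorem \cite{BBD}. So,
for $i\le2$,
$$b_i(X)\le\dim IH^i(X)=\dim IH^{6-i}(X)\le b_{6-i}(X).$$
Both assertions now follow from \eqref{high}.
\end{proof}

Theorem \ref{Open} and Lemma \ref{Top} give Theorem \ref{Main}, with $C_0=2C_1$.

\section{\bf Applications}
In 4.1--4.3, $X$ is a canonical 3-fold and $C_1$ is the constant of Theorem \ref{Open}.

\begin{setup}{\bf Weil divisors.}
Take a resolution $Y\to X$ which is an isomorphism over $X_{\rm reg}$. The kernel of
$H^2(Y,\Q)\to H^2(X_{\rm reg},\Q)\cong H_4(X,\Q)$ is spanned by the exceptional divisors.
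So the group of Weil divisors on $X$ modulo algebraic equivalence has rank at most
$b_4(X)\le C_1K_X^3$. In particular $\rho(X)\le C_1K_X^3$.
\end{setup}

\begin{setup}{\bf Nodes.}
In the proof of Lemma \ref{Top}, the stalk $\mathcal H^2(\mathcal Q)_P$ is $IH^2$ of the
link $L_P$. The exact sequence
$IH^2(X)\to\bigoplus_PIH^2(L_P)\to H^3(X)$ gives
$$\sum_P\dim IH^2(L_P,\Q)\le b_4(X)+b_3(X)\le C_1K_X^3.$$
The link of an ordinary double point is $S^2\times S^3$. Hence $X$ has at most
$C_1K_X^3$ ordinary double points, whatever its other singularities are.
\end{setup}

\begin{setup}{\bf Minimal models.}
Let $X^+$ be a minimal model such that $X^+\to X$ contracts no divisor. This morphism is
an isomorphism over the set $U$ of Theorem \ref{Open}. So Lemma \ref{Top} gives
$b(X^+)\le C_0K_{X^+}^3$. The quadratic growth in Example \ref{Emin} can therefore occur
only in the presence of crepant divisors.
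\end{setup}

\begin{setup}\label{Alldim}{\bf Arbitrary dimension.}
Let $V$ be a smooth projective $n$-fold of general type such that $\varphi_m$ is
generically finite. Let $N^1H^i(V,\Q)$ be the subspace of classes which vanish on some
nonempty Zariski open set. Then
$$\sum_i\dim\big(H^i(V,\Q)/N^1H^i(V,\Q)\big)\le\big(2(n+2)m+2\big)^n\operatorname{vol}(V).$$
Indeed, the left side is a birational invariant. The canonical model of $V$ exists by
\cite{BCHM}, and we apply Theorem \ref{Key} to a Jacobian divisor of level $m$ on it. We
may assume that $V$ contains the resulting open set $U$. Then $H^i(V)/N^1$ is a
subquotient of $H^i(U)$. By \cite{HM,Tak,Tsu}, $m$ may be chosen to depend only on $n$.
This extends the linear bounds of \cite{CJ} from holomorphic forms to all cohomology not
supported on a divisor.
\end{setup}

\begin{setup}{\bf Summary and remarks.}
Question \ref{Q} has a positive answer. We have not computed $C_0$, and the value coming
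from Proposition \ref{Vol} would be very large. We do not know whether the quadratic
growth of Example \ref{Emin} is the worst possible for minimal 3-folds. In dimension at
least $4$ we obtain only \ref{Alldim}, because Section 3 depends on the gap theorem and
on the classification of terminal points.
\end{setup}

\end{document}
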